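\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
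\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\m}{\mathfrak m}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title[Regularity of normal surfaces in positive characteristic]
{A vanishing theorem for general projections and the Eisenbud--Goto bound
for normal surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^r$ be a nondegenerate normal surface of degree $d$ over an
algebraically closed field of characteristic $p$. We prove a vanishing theorem
for a general projection of $X$ which does not require Kodaira vanishing on $X$.
From it we obtain the sharp Eisenbud--Goto inequality $\reg X\le d-r+3$, with no
assumption on the singularities or the multisecant lines of $X$, in each of
three cases: $p$ does not divide $d-r+3$; $H^1(\cO_X)=0$; $X$ is not linearly
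normal. In the one remaining case our bound is larger by one.
\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p\ge 0$, and let
$X\subset\PP^r$ be an integral variety of degree $d$ and codimension $e$ which
is nondegenerate, that is, lies in no hyperplane. The \emph{regularity}
$\reg X$ is the least integer $t$ such that $H^i(\cI_X(t-i))=0$ for all $i>0$.
It bounds the degrees of the equations and syzygies of $X$. Eisenbud and Goto
\cite{EG} conjectured that
\begin{equation}\label{eq:EG}
\reg X\le d-e+1 .
\end{equation}
For curves this is a theorem of Gruson, Lazarsfeld and Peskine \cite{GLP},
valid in every characteristic. For surfaces, Lazarsfeld \cite{La} sharpened an
estimate of Pinkham \cite{Pi} and reached the conjectured value.

\begin{thm}[Lazarsfeld]
If $p=0$ and $X$ is a smooth surface, then $\reg X\le d-r+3$.
\end{thm}

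Niu \cite{Ni} extended this, again in characteristic zero, to normal surfaces
with rational, Gorenstein elliptic or log canonical singularities. Some
hypothesis on $X$ is necessary. McCullough and Peeva \cite{MP} disproved
\eqref{eq:EG} in general, and Han and Kwak \cite{HK} found a counterexample
which is a surface singular along a curve.

Lazarsfeld's method rests on two facts. The first is Kodaira vanishing,
$H^1(\cO_X(-1))=0$, and there is no such theorem for $p>0$ \cite{R1}. The second
is that the fibers of a general projection $X\to\PP^3$ have length at most three.
Its proof uses characteristic zero, and it is false for singular surfaces
(Example~\ref{e:cone}). We show how to do without both.

\begin{thm}[see Theorem~\ref{t:main}]\label{t:main0}
Let $X\subset\PP^r$, $r\ge3$, be a nondegenerate normal surface of degree $d$.
Then
\[
\reg X\le d-r+3
\]
if at least one of the following holds:
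\begin{enumerate}
\item $p$ does not divide $d-r+3$;
\item $H^1(X,\cO_X)=0$;
\item $X$ is not linearly normal.
\end{enumerate}
\end{thm}

For instance, \eqref{eq:EG} holds in every characteristic for all normal
surfaces birational to $\PP^2$ or to a K3 surface. Equality occurs for every $p$
(Example~\ref{e:sharp}). We have not obtained the sharp bound when (1), (2) and
(3) all fail; there we prove only $\reg X\le d-r+4$.

To describe the proof, let $f\colon X\to\PP^3$ be a general projection, and let
$F_j\subset F=f_*\cO_X$ be the submodule generated by the forms of degree at
most $j$. The quotient $F/F_1$ has finite length. Our substitute for Kodaira
vanishing is the following.

\begin{thm}[see Theorem~\ref{t:vanish}]\label{t:vanish0}
Let $p>0$ and $r\ge4$. For $t\ge d-e$, every section of $F_1(t)$ is the
restriction of a form of degree $t$. Moreover, the Fitting ideal
$\Fitt_0(F/F_1)$ is $(d-e-1)$-regular.
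\end{thm}

By duality, a failure of this theorem yields a nonzero map into the cokernel of
Frobenius, and we exclude such a map using Raynaud's theorem on locally exact
differentials \cite{R2}. It then remains to bound the regularity of the
annihilators of the sheaves $F_j/F_{j-1}$. For $r=4$ these are the partial
elimination ideals of Green \cite{Gr}. The alternatives in
Theorem~\ref{t:main0} are needed only for $j=3$.

Section~\ref{s:Pre} adapts Lazarsfeld's construction to sheaves which are not
locally free. Section~\ref{s:vanish} contains the proof of
Theorem~\ref{t:vanish0}. In Section~\ref{s:high} we treat $F_j/F_{j-1}$ for
$j\ge4$ by comparing ordinary powers with Frobenius powers. In
Section~\ref{s:bound} we treat $j=3$ and deduce Theorem~\ref{t:main0}.
Examples and the remaining problem are given in Section~\ref{s:ex}.

\section{Preliminaries}\label{s:Pre}
Until the proof of Theorem~\ref{t:main}, we assume that $p>0$ and that
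$X\subset\PP^r$ is a nondegenerate normal surface of degree $d$ with $r\ge4$.
We put
\[
e=r-2,\qquad c=d-e-1\ge0,\qquad W=H^0(\cO_{\PP^r}(1)),
\]
so that the conjectured bound is $c+2$. The surface $X$ is Cohen--Macaulay; let
$\omega$ be its dualizing sheaf. Let $R_t\subset H^0(\cO_X(t))$ be the space of
restrictions of forms of degree $t$.

We use two elementary facts on $\PP^3$ without further comment. A map of
coherent sheaves which is an isomorphism off a finite set is surjective on
$H^1$. For an ideal sheaf $J$ of finite colength, $H^1(J(t))=0$ means that the
forms of degree $t$ surject onto $\cO/J$; this persists when $t$ or $J$ is
enlarged, and for $t\ge-1$ it implies that $J$ is $(t+1)$-regular.

\subsection{General projections}
Let $x_0,\dots,x_3,y_1,\dots,y_{e-1}$ be a general basis of $W$. Put
$S=k[x_0,\dots,x_3]$, and let $f\colon X\to P=\PP^3$ be the finite morphism
given by the $x_i$. We write $\cO=\cO_P$, $Y=f(X)$ and $F=f_*\cO_X$. Let
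$F_j\subset F$ be the $\cO$-submodule generated by the monomials of degree at
most $j$ in the $y_i$. Then $F_j=F$ for large $j$. Put
\[
Q_j=F/F_j,\qquad \fa=\Fitt_0(Q_1).
\]

If $H\subset P$ is a general plane, then $C=f^{-1}(H)$ is a general hyperplane
section of $X$. It is smooth and connected, and we denote its genus by $g$. The
map $C\to H$ is a general projection, so it is birational onto a nodal curve
\cite[IV.3.5, IV.3.10]{Ha}. Thus $X\to Y$ is birational, and the fibers over $H$
have length at most two. Linear forms separate such fibers, so $\supp Q_1$
misses $H$. Hence $Q_1$ has finite length.

\begin{lem}\label{l:red}
Let $t\ge c+1$. Then $\reg X\le t+1$ if the following conditions hold.
\begin{enumerate}
\item $H^0(F_1(t))\subset R_t$.
\item For each $j\ge2$ there is an ideal sheaf $J$ of finite colength with
$JF_j\subset F_{j-1}$ and $H^1(J(t-j))=0$.
\end{enumerate}
\end{lem}
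\begin{proof}
The sheaf $F_j/F_{j-1}$ is a quotient of a sum of copies of $(\cO/J)(-j)$. By
(2), its sections in degree $t$ are spanned by the products of $S_{t-j}$ with
monomials of degree $j$ in the $y_i$. So $R_t\to H^0(Q_1(t))$ is surjective, and
(1) gives $H^1(\cI_X(t))=0$.

The curve $C\subset\PP^{r-1}$ is $(c+2)$-regular by \cite[Theorem 1.1]{GLP}.
Hence $H^i(\cI_X(u))\to H^i(\cI_X(u+1))$ is injective for $i\ge2$ and
$u\ge c+2-i$. These groups are therefore zero by Serre vanishing.
\end{proof}

\subsection{The dual of the sheaf of relations}
The construction in this subsection is that of \cite{La}, except that our
generators need not generate $F$ everywhere.

Let $A_1=\cO\oplus\cO(-1)^{e-1}$, mapped to $F$ by $1,y_1,\dots,y_{e-1}$. The
letter $A$ stands either for $A_1$ or for $A_1\oplus\cO(-a)$, $a\in\{1,2\}$. In
the second case the last summand is mapped to $F$ by a section
$\xi\in H^0(\cO_X(a))$, and we require $\xi\notin W$ if $a=1$. Let
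$\rho=\rank A$, let $E_A$ be the kernel of $A\to F$, and let $\fa_A$ be the
zeroth Fitting ideal of the cokernel.

Extend $A\to F$ to a surjection $A\oplus L_0\to F$, where $L_0$ is a sum of line
bundles. Its kernel $L_1$ is locally free, because $F$ is Cohen--Macaulay of
codimension one. The projection $\Phi\colon L_1\to L_0$ is quasi-isomorphic to
the complex $[A\to F]$, placed in degrees $0$ and $1$.

\begin{defn}
We put $G_A=(\Coker\Phi^\vee)(-2)$. Equivalently, $G_A(2)$ is the derived dual
of $[A\to F]$.
\end{defn}

Since $\mathcal Ext^1(F,\cO)=f_*\omega(4)$, there is an exact sequence
\begin{equation}\label{eq:G}
0\to A^\vee(-2)\to G_A\to f_*\omega(2)\to0,
\end{equation}
and Serre duality gives
\begin{equation}\label{eq:dual}
H^i(G_A(t))^*\cong\mathbb H^{3-i}\bigl([A\to F](-t-2)\bigr).
\end{equation}
Off $\supp Q_1$, the sheaf $G_A=E_A^\vee(-2)$ is locally free of rank $\rho$.
Its first Chern class $c_A$ is $c$ for $A=A_1$, and $c+a-2$ for
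$A=A_1\oplus\cO(-a)$. The maximal minors of $\Phi$ and the wedge product define
maps
\begin{equation}\label{eq:wedge}
\Lambda^{\rho}G_A\twoheadrightarrow\fa_A(c_A),\qquad
\Lambda^{\rho-1}G_A\to E_A(c_A+2),
\end{equation}
which are isomorphisms off a finite set.

The definition of $G_A$, together with \eqref{eq:dual}, applies to any
two-dimensional Cohen--Macaulay sheaf $F'\supset F$ in place of $F$. It gives a
sheaf $G'_A$ with a natural map $G'_A\to G_A$.

\begin{lem}\label{l:reg}
If $H^0(F')=H^0(F)$ and $H^1(F'(-1))=0$, then $G'_A$ is $0$-regular.
\end{lem}
\begin{proof}
By \eqref{eq:dual}, the groups $H^i(G'_A(-i))$ for $i=1,2,3$ are dual to
$H^1(F'(-1))$, to the cokernel of $H^0(A)\to H^0(F')$, and to the kernel of
$H^0(A(1))\to H^0(F'(1))$. All three are zero.
\end{proof}

\subsection{Exterior powers}
In characteristic $p$ an exterior power need not be a summand of the tensor
power, so we argue directly.

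\begin{lem}\label{l:ext}
Let $\cG$ be a $0$-regular coherent sheaf on $P$. Then $H^1((\Lambda^j\cG)(t))=0$
for $j\ge1$ and $t\ge-1$.
\end{lem}
\begin{proof}
We may assume $j\ge2$. Put $L=H^0(\cG)$ and $K=\ker(L\otimes\cO\to\cG)$; then
$K$ is $1$-regular. We have exact sequences
\begin{gather*}
0\to\cN\to\Lambda^jL\otimes\cO\to\Lambda^j\cG\to0,\\
0\to\cZ\to K\otimes\Lambda^{j-1}L\to\cN\to0 .
\end{gather*}
As $H^2(K(t))=0$, they give an injection
$H^1((\Lambda^j\cG)(t))\subset H^3(\cZ(t))$.

For $\kappa\in H^0(K(1))$ and $\lambda\in\Lambda^{j-2}L$, the element
$\kappa\otimes(\kappa\wedge\lambda)$ is a section of $\cZ(2)$. These sections
span $\cZ(2)$ at the generic point of $P$, as one sees by extending a basis of
$K$ to a basis of $L$ over the function field. So there is a map
$\cO(-2)^N\to\cZ$ with torsion cokernel. Since $H^3(\cO(t-2))=0$, we get
$H^3(\cZ(t))=0$.
\end{proof}

\section{A vanishing theorem for general projections}\label{s:vanish}
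This section is devoted to the following statement.

\begin{thm}\label{t:vanish}
With the notation of Section~\ref{s:Pre}:
\begin{enumerate}
\item $H^1(\fa_A(c_A-1))=0$. In particular, $\fa$ is $c$-regular.
\item $H^0(F_1(t))\subset R_t$ for $t\ge c+1$.
\end{enumerate}
\end{thm}

By \eqref{eq:wedge}, it is enough to prove
\begin{equation}\label{eq:goal}
H^1((\Lambda^jG_A)(t))=0\qquad(t\ge-1)
\end{equation}
for $j=\rho$ and every $A$, and for $j=\rho-1$ and one $A$ with $c_A=c$. If
$H^1(\cO_X(-1))=0$, this follows from Lemmas~\ref{l:reg} and \ref{l:ext} with
$F'=F$. \textbf{For the rest of this section we assume that
$H^1(\cO_X(-1))\ne0$.}

\subsection{The cokernel of Frobenius}
Let $\Fr$ be the absolute Frobenius. Since $X$ is Cohen--Macaulay, we can fix
$q=p^\nu$ with $H^1(\cO_X(-q))=0$. Put
\[
\cB=(\Fr^\nu_*\cO_X)/\cO_X,\qquad \cK=\mathcal Hom(\cB,\omega).
\]
The sheaf $\cB$ is torsion free by normality, and it is locally free on the
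smooth locus $U$ of $X$. The map $H^0(\cB(-1))\to H^1(\cO_X(-1))$ is surjective,
so $H^0(U,\cB(-1))\ne0$.

We use the following theorem of Raynaud \cite[Th\'eor\`eme 4.1.1]{R2}: on a
smooth connected projective curve $C$, a general line bundle $L$ of degree zero
satisfies $H^0((\Fr_*\cO_C/\cO_C)\otimes L)=0$.

\begin{lem}\label{l:slope}
For a general hyperplane section $C$, every nonzero subsheaf of $\cB|_C$ has
slope at most $g-1$. Consequently $\Hom_U(\cK(3),\cB)=0$.
\end{lem}
\begin{proof}
We have $(\Fr^\nu_*\cO_X)|_C=\Fr^\nu_*(\cO_X/\cO_X(-qC))$. So $\cB|_C$ has a
filtration with quotients
\[
\Fr^\nu_*(\cO_C(-i))\quad(0<i<q),\qquad
\Fr^i_*(\Fr_*\cO_C/\cO_C)\quad(0\le i<\nu).
\]
The map $L\mapsto L^{p}$ is surjective on $\mathrm{Pic}^0(C)$. The projection
formula and Raynaud's theorem therefore give $H^0(\cB|_C\otimes L)=0$ for general
$L$ of degree zero. The first assertion follows by Riemann--Roch.

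Now $\cK(3)|_C$ is the tensor product of $\cB^\vee|_C$ with a line bundle of
degree $2g-2+2d$, so its quotient bundles have slope at least $g-1+2d$. Hence
every map $\cK(3)\to\cB$ on $U$ vanishes along a general $C$, and is zero.
\end{proof}

By Lemma~\ref{l:slope} there is a largest integer $m$ with
$H^0(U,\cB(-m))\neq0$, and $m\ge1$. The next proof uses the description of the
kernel of Frobenius by exact differentials (cf.\ \cite[Theorem 1]{Mu}).

\begin{lem}\label{l:sigma}
There is a nonzero section $\sigma\in H^0(\omega(1-m))$.
\end{lem}
\begin{proof}
On $U$, the sheaf $\cB$ has a filtration whose quotients embed in
$\Fr^i_*\Omega_U$, $1\le i\le\nu$. By adjunction, a nonzero map
$\cO_U(m)\to\cB$ gives a nonzero section of $\Omega_U(-p^im)$ for some $i\ge1$.
Since $\Omega_U(2)$ is globally generated, a wedge product gives a nonzero
section of $\omega(2-p^im)$ on $U$, and it extends to $X$. Finally,
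$p^im\ge m+1$.
\end{proof}

We fix $\sigma$ before choosing the general basis of $W$. Multiplication by
$\sigma$ defines a map $A_1(m+1)\to F(m+1)\to f_*\omega(2)$. By \eqref{eq:G} it
lifts to a map
\[
\mu\colon A_1(m+1)=\cO(m+1)\oplus\cO(m)^{e-1}\longrightarrow G_A,
\]
and the lift is unique because $m\ge1$.

\begin{lem}\label{l:mu}
For $A=A_1$, the map $\mu$ is an isomorphism at the generic point of $Y$.
\end{lem}
\begin{proof}
Let $T$ be the irreducible variety of those bases of $W$ for which
$x_0,\dots,x_3$ have no common zero on $X$. Over any affine open subset of $T$,
the constructions of $\Phi$, $G_{A_1}$ and $\mu$ can be made in the family, and
they commute with restriction to the fibers. Surjectivity of $\mu$ at $f(x)$ is
thus an open condition on $X\times T$. As source and target have rank $e$, it
suffices to verify it for one basis and one point.

Let $\Gamma\subset\PP^e$ be a general linear section of $X$ of codimension two.
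It consists of $d\ge e+1$ reduced points of $U$ at which $\sigma$ does not
vanish. They are in linearly general position, for otherwise $C$ would be
strange \cite[Lemma 1.1]{Rat}, contrary to \cite[IV.3.9]{Ha}. So $e$ of them
span a space $\Pi\cong\PP^{e-1}$ which meets $X$ in just these $e$ reduced
points. Take as center of projection a hyperplane of $\Pi$ missing them, and let
$z\in Y$ be their common image.

Then $A_1\otimes k(z)\to F\otimes k(z)$ is bijective. Hence, near $z$, the sheaf
$E_{A_1}$ is free and lies in $\m_zA_1$, and $G_{A_1}(2)=E_{A_1}^\vee$. The
first map of \eqref{eq:G} therefore vanishes at $z$, so that
$G_{A_1}\otimes k(z)=f_*\omega(2)\otimes k(z)$. Since $\sigma$ generates
$\omega(1-m)$ along $f^{-1}(z)$, the map $\mu$ is surjective at $z$.
\end{proof}

Now take $F'=f_*\Fr^\nu_*\cO_X$. By Lemma~\ref{l:reg}, $G'_A$ is $0$-regular and
hence globally generated. The kernel of $G'_A\to G_A$ is $f_*\cK(2)$, and the
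cokernel is supported on $f(X\setminus U)$. Let $U^\circ\subset X$ be the
complement of the preimage of the finite set $\supp Q_1\cup f(X\setminus U)$. A
locally free sheaf on $U$ has the same sections on $U^\circ$ as on $U$.

\begin{prop}\label{p:crit}
Let $j\ge2$. If $\Hom_{U^\circ}((f^*\Lambda^{j-1}G_A)(1),\cB)=0$, then
\eqref{eq:goal} holds.
\end{prop}
\begin{proof}
Let $G^\circ\subset G_A$ be the image of $G'_A$. It is enough to prove the
vanishing for $\Lambda^jG^\circ$. The kernel of
$\Lambda^jG'_A\to\Lambda^jG^\circ$ is a quotient of
$\Lambda^{j-1}G'_A\otimes f_*\cK(2)$, a sheaf supported on $Y$. In view of
Lemma~\ref{l:ext}, it suffices to show that
\[
H^2\bigl(X,f^*\Lambda^{j-1}G'_A\otimes\cK(t+2)\bigr)=0 .
\]
By Serre duality and restriction to $U^\circ$, the dual of this group embeds in
$\Hom_{U^\circ}((f^*\Lambda^{j-1}G'_A)(t+2),\cB)$. Multiplying by a nonzero form,
we reduce to $t=-1$.

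Let $\alpha$ be such a homomorphism. Since $G'_A$ is globally generated, the
kernel of $\Lambda^{j-1}G'_A\to\Lambda^{j-1}G^\circ$ is a quotient of a sum of
copies of $f_*\cK(2)$. The map $f^*f_*\cK\to\cK$ is surjective with torsion
kernel, because $X\to Y$ is finite and birational. By Lemma~\ref{l:slope},
$\alpha$ vanishes on each of these copies. Thus it factors through
$(f^*\Lambda^{j-1}G_A)(1)$ and is zero.
\end{proof}

\begin{cor}\label{c:big}
The vanishing \eqref{eq:goal} holds if $A=A_1$ and $j\ge2$, and for every $A$ if
$j\ge3$.
\end{cor}
\begin{proof}
By Lemma~\ref{l:mu}, $G_{A_1}$ is generated at the generic point of $Y$ by
$A_1(m+1)$. If $\rho=e+1$, then $G_A$ surjects onto $G_{A_1}$ and is generated by
global sections at that point, so it is generated there by $A_1(m+1)\oplus\cO$.
In the stated cases, $\Lambda^{j-1}G_A$ is therefore generated at that point by
line bundles $\cO(i)$ with $i\ge m$. By the choice of $m$, no $\cO_U(i+1)$ maps
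nontrivially to $\cB$. Now apply Proposition~\ref{p:crit}.
\end{proof}

This proves Theorem~\ref{t:vanish} (1), and also (2) when $e\ge3$.

\subsection{Surfaces of codimension two}
Let $e=2$, write $y=y_1$, and take $A=A_1\oplus\cO(-2)$ with $\xi=y^2$. Then
$G=G_A$ has rank three and $c_A=c$. By Proposition~\ref{p:crit} with $j=2$, the
following completes the proof of Theorem~\ref{t:vanish}.

\begin{prop}
$\Hom_{U^\circ}((f^*G)(1),\cB)=0$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:mu}, the cokernel of $\mu\colon\cO(m+1)\oplus\cO(m)\to G$ is
free of rank one at the generic point of $Y$. Modulo torsion it is $I(s)$, where
$I$ is an ideal sheaf of codimension at least two and $s\le c-2m-1\le d-6$. The
map $G\to\cO(s)$ is a nonzero section of $E_A(s+2)$. In other words, it is a
nonzero form of degree $s+2$ which vanishes on $X$ and has degree at most two in
$y$.

\begin{clm}\label{cl:coprime}
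Two coprime forms of degree at most $s+2$ vanish on $X$.
\end{clm}
\begin{proof}[Proof of Claim~\ref{cl:coprime}]
We first show that $X$ lies on no quadric. As $H^1(\cO_X(-1))\ne0$, it suffices
to show that a normal surface on an integral quadric in $\PP^4$ is
arithmetically Cohen--Macaulay. On a smooth quadric it is a complete
intersection. A singular quadric has coordinate ring $B[z]$, with $B$ a normal
graded hypersurface ring of dimension three. The ideal of the surface in $B[z]$
is divisorial, hence isomorphic to $M[z]$ for a divisorial ideal $M$ of $B$. It
has depth three at the vertex of the quadric, since the surface is
Cohen--Macaulay. So $M$ has depth three at $B_+$, and $M[z]$ has depth four at
the irrelevant ideal, as required.

For a general center of projection $o\in\PP^4$, take a nonzero form of least
degree which vanishes on $X$ and has degree at most two in $y$. Its degree is at
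most $s+2$, and is the same for all general $o$. The form is irreducible by
minimality. Its degree is at least three, so it vanishes at $o$. A second general
center, outside this hypersurface, gives a different irreducible form.
\end{proof}

\begin{clm}\label{cl:genus}
$g-1<(s+1)d-s(s+1)/2$.
\end{clm}
\begin{proof}[Proof of Claim~\ref{cl:genus}]
Put $n=s+1$. Let $(h_i)$ be the first difference of the Hilbert function
$H_\Gamma$ of a general plane section $\Gamma$ of $C$. Then $\sum h_i=d$, and
Castelnuovo's inequality reads $g-1\le\sum(i-1)h_i$. So it is enough to show
that
\[
\Sigma:=\sum_i(n+1-i)h_i>n(n-1)/2 .
\]
By Claim~\ref{cl:coprime}, $(h_i)$ is the Hilbert function of a quotient of
$k[u,v]$ by an ideal whose elements of degree $n+1$ have no common factor. Thus
$h_i=i+1$ below the initial degree of the ideal, and afterwards $h_i$ does not
increase. From $i=n$ on it decreases strictly until it is zero. Hence
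\[
h_{n-j}\ge\min\{n-j+1,h_n\},\qquad h_{n+j}\le\max\{h_n-j,0\}
\]
for $1\le j\le n$, and $h_i=0$ for $i>2n$. We have
$\Sigma=d+\sum_{j=1}^n j(h_{n-j}-h_{n+j})$.

If $h_n=n+1$, each difference is nonnegative and $d\ge(n+1)(n+2)/2$. If
$1\le h_n\le n$, each difference is positive. If $h_n=0$, then
$\Sigma=\sum_{j=0}^nH_\Gamma(j)\ge(n+1)(n+2)/2$, because $d\ge n+1$. The claim
follows in all cases.
\end{proof}

Suppose that $\alpha\colon(f^*G)(1)\to\cB$ is nonzero on $U^\circ$. It kills the
image of $\mu$ by the choice of $m$. As $\cB$ is torsion free, $\alpha$ factors
through $I\cO_X(s+1)$. Restricting to $C=f^{-1}(H)$ for a general plane $H$ and
using Lemma~\ref{l:slope}, we obtain
\begin{equation}\label{eq:deg}
(s+1)d-\operatorname{length}(\cO_C/I\cO_C)\le g-1 .
\end{equation}

The projection of $C$ is general, so no zero of $\sigma$ lies over a node $z$ of
$f(C)$. Hence $\mu$ maps onto the two-dimensional space $f_*\omega(2)\otimes k(z)$,
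and $I=\cO$ at $z$. Away from the nodes, $C\to H$ is an embedding. Therefore the
length in \eqref{eq:deg} is at most that of $\cO_H/I\cO_H$.

The sheaf $G|_H$ is a quotient of the $0$-regular sheaf $G'_A|_H$ by a torsion
subsheaf, so $H^1(G|_H(-1))=0$. The kernel $\cN$ of $G|_H\to I\cO_H(s)$ contains
$\cO_H(m+1)\oplus\cO_H(m)$ with torsion quotient, so $H^2(\cN(-1))=0$. It follows
that $H^1(I\cO_H(s-1))=0$, and $\cO_H/I\cO_H$ has length at most $s(s+1)/2$. Now
\eqref{eq:deg} contradicts Claim~\ref{cl:genus}.
\end{proof}

\section{Frobenius powers and generators of high degree}\label{s:high}
We drop the assumption on $H^1(\cO_X(-1))$. Our goal is condition (2) of
Lemma~\ref{l:red} for $t=c+1$ and $j\ge4$. If $N$ is a module of finite length
over a discrete valuation ring with uniformizer $\varpi$, let $\ell(N)$ be its
length, and let $\varepsilon(N)$ be the least $a\ge0$ with $\varpi^aN=0$.

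The first lemma is of Brian\c con--Skoda type. As in \cite{LT}, the proof uses
top cohomology on a blow-up.

\begin{lem}\label{l:BS}
Let $(R,\m)$ be the local ring of $P$ at a closed point, $N\ne0$ an $R$-module of
finite length, and $\mathfrak c$ an $\m$-primary ideal. Let $\lambda>0$, and
assume that
\[
\ell(N\otimes V)+2\varepsilon(N\otimes V)\le\lambda\,v(\mathfrak c)
\]
for every discrete valuation ring $(V,v)$ of the fraction field of $R$ which
dominates $R$. Then there is an integer $n_0$ such that
$\mathfrak c^n\subset(\ann N)^{[q]}$ for every power $q$ of $p$ and every
$n\ge\lambda q+n_0$.
\end{lem}
\begin{proof}
Let $\Psi\colon K_1\to K_0$ be a free presentation of $N$, with $\rank K_0=s$.
Let $Z\to\Spec R$ be the normalized blow-up of the product of $\mathfrak c$ and
the Fitting ideals of $N$. It is an isomorphism over the punctured spectrum
$Z^\circ$. All the Fitting ideals become invertible, so locally on $Z$ the matrix
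$\Psi$ is equivalent to $(\operatorname{diag}(\delta_1,\dots,\delta_s)\mid0)$
with $\delta_i\mid\delta_{i+1}$. The elements $\delta_1\cdots\delta_s$ and
$\delta_s$ define invertible ideals $\ff$ and $\fe$. Their orders along an
exceptional divisor with local ring $V$ are $\ell(N\otimes V)$ and
$\varepsilon(N\otimes V)$.

A high power $\cM\subset\cO_Z$ of the blown-up ideal satisfies $H^2(Z,\cM)=0$.
Choose $n_0$ with $\mathfrak c^{n_0}\cO_Z\subset\cM$. Since $Z$ is normal, the
hypothesis gives
\[
\mathfrak c^n\cO_Z\subset\cM\fe^{2q}\ff^{q}\qquad(n\ge\lambda q+n_0).
\]

Let $\Psi^{[q]}$ be the matrix of $q$-th powers of the entries of $\Psi$.
Frobenius is flat on $R$, so $\Coker\Psi^{[q]}$ has annihilator $(\ann N)^{[q]}$.
Consider the beginning of its Buchsbaum--Rim complex \cite{BR},
\[
K_3=\Lambda^{s+2}K_1\otimes K_0^\vee\to K_2=\Lambda^{s+1}K_1\to K_1
\xrightarrow{\Psi^{[q]}}K_0 .
\]
The first map is contraction with one row of $\Psi^{[q]}$, and the second is
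contraction with all its rows. From the diagonal form we see that, on $Z$, the
homology sheaves at $K_0$, $K_1$, $K_2$ are killed by $\fe^q$, $\ff^q$, $\fe^q$,
respectively.

Let $b\in\mathfrak c^n$ and $x\in K_0$, and fix a finite affine open cover of
$Z$. Then $bx$ lifts to a \v Cech $0$-cochain $\gamma_0$ of $\cM\fe^q\ff^qK_1$.
The coboundary of $\gamma_0$ lifts to a $1$-cochain $\gamma_1$ of $\cM\fe^qK_2$.
The coboundary of $\gamma_1$ takes values in the image $\cN$ of $\cM K_3$. The
fibers of $Z\to\Spec R$ have dimension at most two, so $H^2$ is right exact and
$H^2(Z,\cN)=0$. Subtracting a cochain of $\cN$, we may assume that $\gamma_1$ is
a cocycle.

Now restrict to $Z^\circ$. Since $H^1(Z^\circ,K_2)=0$, we can correct $\gamma_0$
by the image of a cochain of $K_2$ so that it becomes an element of
$H^0(Z^\circ,K_1)=K_1$. Thus $bx$ lies in the image of $\Psi^{[q]}$, and
$b\in(\ann N)^{[q]}$.
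\end{proof}

The algebra structure of $F$ provides the required estimate.

\begin{lem}\label{l:val}
Let $j\ge4$ and $z\in\supp Q_{j-1}$. Then $j\le c+1$, and the hypothesis of
Lemma~\ref{l:BS} holds for $N=(Q_{j-1})_z$, $\mathfrak c=\fa_z$ and
$\lambda=1-(j-4)/c$.
\end{lem}
\begin{proof}
We regard the $y_l$ as functions on an affine chart containing $z$. For
$1\le i\le j-1$, let $\ell_i$, $\varepsilon_i$ and $\nu_i$ be the length, the
exponent and the minimal number of generators of $(Q_i)_z\otimes V$. Note that
$\ell_1=v(\fa_z)$ and $\varepsilon_{i-1}\ge\varepsilon_i$.

The $y_l$ act on $D=\Hom_V(F_z\otimes V,\ V[1/\varpi]/V)$. Let $D_i\subset D$
consist of the functionals which vanish on the image of $F_i$. This is the dual
of $(Q_i)_z\otimes V$. Put
\[
D_i^{(a)}=\{\varphi\in\varpi^aD_i\mid\varpi\varphi=0\}.
\]
This vector space is nonzero exactly for $0\le a<\varepsilon_i$, and
\[
\ell_i=\sum_{a\ge0}\dim D_i^{(a)},\qquad \nu_i=\dim D_i^{(0)} .
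\]
For $i\ge2$, the space $D_{i-1}^{(a)}$ contains $D_i^{(a)}$ and all
$y_lD_i^{(a)}$. A subspace of $D_i^{(a)}$ stable under the $y_l$ kills every
monomial, so it is zero. Hence $D_{i-1}^{(a)}\supsetneq D_i^{(a)}$ for
$a<\varepsilon_i$, and
\[
\ell_{i-1}\ge\ell_i+\varepsilon_i,\qquad \nu_{i-1}\ge\nu_i+1 .
\]

We have $\fa_z\subset\m_z^{\nu_1}$, and $\fa(c)$ is globally generated by
Theorem~\ref{t:vanish}. So $\nu_1\le c$, and $1\le\nu_{j-1}\le c-j+2$. Write
$\varepsilon=\varepsilon_{j-1}$ and $L=\ell_{j-1}+(j-2)\varepsilon$. Then
$L\le\ell_1$. Also $L\le c\,\varepsilon$, since
$\ell_{j-1}\le\nu_{j-1}\varepsilon$. Therefore
\[
\ell_{j-1}+2\varepsilon=L-(j-4)\varepsilon\le\lambda L\le\lambda\ell_1 .
\qedhere
\]
\end{proof}

\begin{prop}\label{p:high}
Let $j\ge4$ and $J=\ann Q_{j-1}$. Then $H^1(J(c+1-j))=0$.
\end{prop}
\begin{proof}
We may assume $Q_{j-1}\ne0$. By Lemmas~\ref{l:BS} and \ref{l:val}, there is an
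$n_0$ such that $\fa^n\subset J^{[q]}$ for all $q=p^\nu$ and
$n=\lceil\lambda q\rceil+n_0$. Since $\fa$ is $c$-regular and has finite
colength, $\fa^n$ is $nc$-regular \cite{Ch}. Put $t=c+1-j$, so that
$\lambda c=t+3$. For large $q$ we have
\[
nc\le(t+3)q+(n_0+1)c\le(t+4)q-4,
\]
and hence $H^1(J^{[q]}((t+4)q-4))=0$. By the projection formula, this group is
$H^1(J(t+4)\otimes\Fr^\nu_*\cO(-4))$. As $P$ is Frobenius split, $\cO(-4)$ is a
direct summand of $\Fr^\nu_*\cO(-4)$. Thus $H^1(J(t))=0$.
\end{proof}

\section{An upper bound for the regularity}\label{s:bound}
It remains to treat $F_3/F_2$. Put $\fb=\Fitt_1(Q_1)\supset\fa$.

\begin{lem}\label{l:fitt}
$\fb F_3\subset F_2$.
\end{lem}
\begin{proof}
We work locally, with a presentation of $Q_1$ on $s\ge1$ generators. For
relations $r_1,\dots,r_{s-1}\in\cO^s$ and $v\in\cO^s$, put
$b(v)=\det(r_1,\dots,r_{s-1},v)$. Such elements generate $\fb$. By Cramer's rule,
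$b(v)w-b(w)v$ is a combination of the $r_i$ for all $v,w$.

Let $v$ represent $\xi\in F$, and let $w$ represent $\eta\in F_2$. Then
$b(v)\eta\in b(w)\xi+F_1$. Moreover $b(w)$ belongs to $\Fitt_0(Q_1/\cO\eta)$, so
it annihilates $Q_2$. Therefore
\[
b(v)y_l\eta\in b(w)y_l\xi+y_lF_1\subset F_2
\]
for every $l$.
\end{proof}

\begin{prop}\label{p:three}
We have $H^1(\fb(c-2))=0$ in each of the following cases:
\begin{enumerate}
\item $p$ does not divide $c+2$;
\item $H^1(\cO_X)=0$;
\item $X$ is not linearly normal.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We may assume that $x_0$ does not vanish on $\supp Q_1$, and we view $\fa$
and $\fb$ as homogeneous ideals of $S[1/x_0]$. Put
$\partial_i=\partial/\partial x_i$. Differentiating a determinant shows that
$\partial_i\fa\subset\fb$. Let $h\in S[1/x_0]$ have degree $c-2$. By
Theorem~\ref{t:vanish} (1), there are $h_i\in S_{c-1}$ with $x_ih-h_i\in\fa$.
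Euler's formula gives
\[
(c+2)h=\sum_{i=0}^3\partial_i(x_ih)\equiv\sum_{i=0}^3\partial_ih_i\pmod{\fb}.
\]
So $h$ is congruent modulo $\fb$ to an element of $S_{c-2}$.

(3) Choose $\xi\in H^0(\cO_X(1))\setminus W$, and let $A=A_1\oplus\cO(-1)$. Then
$c_A=c-1$, so $H^1(\fa_A(c-2))=0$ by Theorem~\ref{t:vanish} (1). A presentation
of $\Coker(A\to F)$ is obtained from one of $Q_1$ by adding a single relation.
Hence $\fa_A\subset\fb$, and the assertion follows.

(2) By (3) we may assume that $X$ is linearly normal. Since $C$ is reduced and
connected, $H^1(\cO_X(-1))$ injects into $H^1(\cO_X)=0$. So $G=G_{A_1}$ is
globally generated by Lemma~\ref{l:reg}, and every nonzero map $G\to\cO$ splits.
Write $G=\cO^u\oplus\cG$ with $\Hom(\cG,\cO)=0$; then $H^3(\cG(-4))=0$. By
\eqref{eq:dual},
\[
H^1(G(-2))^*=H^1(\cO_X)=0,\qquad H^2(G(-3))^*=H^0(\cO_X(1))/W=0 .
\]
Thus $\cG(-1)$ is $0$-regular.

Let $n=e-u$ be the rank of $\cG$. The summands of $\Lambda^eG$ other than
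$\Lambda^n\cG$ are torsion, so \eqref{eq:wedge} gives a surjection
$\Lambda^n\cG\to\fa(c)$ which is an isomorphism off a finite set. If $n=0$, then
$\fa=\cO$. If $n\ge1$, Lemma~\ref{l:ext} applied to $\cG(-1)$ gives
$H^1(\fa(c-n-1))=0$. In both cases $H^1(\fb(c-2))=0$.
\end{proof}

\begin{thm}\label{t:main}
Let $X\subset\PP^r$, $r\ge3$, be a nondegenerate normal surface of degree $d$
over an algebraically closed field of characteristic $p\ge0$. If $p$ does not
divide $d-r+3$, or $H^1(\cO_X)=0$, or $X$ is not linearly normal, then
$\reg X\le d-r+3$. In the remaining case, $\reg X\le d-r+4$.
\end{thm}
\begin{proof}
If $r=3$, then $\reg X=d$. Let $r\ge4$ and $p>0$. We apply Lemma~\ref{l:red} with
$t=c+1$. Its condition (1) is Theorem~\ref{t:vanish} (2). For condition (2) we
take the following ideals:
\begin{itemize}
\item $J=\fa$ for $j=2$, by Theorem~\ref{t:vanish} (1);
\item $J=\fb$ for $j=3$, by Lemma~\ref{l:fitt} and Proposition~\ref{p:three};
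\item $J=\ann Q_{j-1}$ for $j\ge4$, by Proposition~\ref{p:high}.
\end{itemize}
This gives $\reg X\le c+2=d-r+3$. In the remaining case we take $t=c+2$ and use
$J=\fa$ for $j=3$ as well.

If $p=0$, spread $X$ out to a flat family over a finitely generated subring of
$k$ in which $d-r+3$ is invertible. The geometric fiber over a general closed
point is a nondegenerate normal integral surface of degree $d$, in a
characteristic not dividing $d-r+3$. The bound for $X$ follows by semicontinuity.
\end{proof}

\begin{cor}
Let $X\subset\PP^r$ be a nondegenerate normal variety of dimension $n\ge2$,
degree $d$ and codimension $e\ge1$, whose homogeneous coordinate ring has depth
at least $n-1$. If $p$ does not divide $d-e+1$, then $\reg X\le d-e+1$. The
condition on the depth holds for every projectively normal threefold.
\end{cor}
\begin{proof}
A section by $n-2$ general hyperplanes is a nondegenerate normal surface
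\cite{Se} of the same degree and codimension. The corresponding linear forms are
a regular sequence on the coordinate ring, and the quotient has positive depth.
So it is the coordinate ring of the surface, and the two regularities agree.
\end{proof}

\section{Examples}\label{s:ex}
The first example shows that Theorem~\ref{t:main0} is sharp for every $p$,
including those which divide $d-r+3$.

\begin{ex}\label{e:sharp}
Let $a\ge4$, and let $X\subset\PP^5$ be the surface of points
\[
(su:tu:s^av:s^{a-1}tv:st^{a-1}v:t^av).
\]
It is the smooth scroll joining a line to a smooth rational curve $D$ of degree
$a$ in a complementary $\PP^3$. It has degree $a+1$ and is not linearly normal,
so $\reg X\le a-1$. The curve $D=X\cap\PP^3$ has type $(1,a-1)$ on a smooth
quadric. Hence some line meets $X$ in a finite scheme of length $a-1$, and the
ideal of $X$ needs a generator of degree at least $a-1$. Thus
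$\reg X=a-1=d-r+3$.
\end{ex}

Generators of arbitrarily high degree, as treated in Section~\ref{s:high}, do
occur.

\begin{ex}\label{e:cone}
Let $X\subset\PP^4$ be the cone over a smooth complete intersection of two
surfaces of degree $n\ge3$ in $\PP^3$. It is normal. The fiber of a general
projection through the vertex is $\Spec k[y]/(y^n)$, so $F_j\ne F_{j-1}$ for all
$1\le j\le n-1$.
\end{ex}

By Lemma~\ref{l:red}, the case left open in Theorem~\ref{t:main} would follow
from a positive answer to the next question.

\begin{prob}
Let $X$ be linearly normal with $H^1(\cO_X)\ne0$, and let $p$ divide $d-r+3$.
Is $H^1(\fb(c-2))=0$?
\end{prob}

\end{document}
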